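\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Lop}{\mathcal L}
\newcommand{\J}{\mathcal J}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\bH}{\mathbf H}
\newcommand{\gH}{\nabla_{\mathbb H}}
\newcommand{\DH}{D^2_{\mathbb H}}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title[Harnack's inequality in $\Hn$ without uniform ellipticity]{A sharp Harnack inequality for non-uniformly elliptic non-divergent equations in the Heisenberg group}
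\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Harnack's inequality for non-divergence form equations in the Heisenberg group $\Hn$ whose measurable coefficient matrix need not be continuous, symplectic, or uniformly positive definite. It suffices that an explicit measure of the degeneracy of the matrix lie in $L^q$ for some $q>Q=2n+2$, or in the Lorentz space $L^{Q,1}$. For $n\ge2$ the range of $q$ is optimal, since the inequality fails at $q=Q$. For $n\geq 2$ we also determine how fast the Harnack constant grows with the degeneracy.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns nonnegative solutions of
$$\Lop_Au=\sum_{i,j=1}^{2n}a_{ij}(z)X_iX_ju=0,\qquad z\in\Omega\subset\R^{2n+1},$$
where the $X_i$ generate the Heisenberg group $\Hn$, of homogeneous dimension $Q=2n+2$. The matrix $A=(a_{ij})$ is symmetric and measurable, with extreme eigenvalues $0<\lambda(z)\le\Lambda(z)$. We ask how much $A$ may degenerate before Harnack's inequality is lost.

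The published analogues in $\Hn$ of the theorem of Krylov and Safonov \cite{KS} assume that $\Lambda/\lambda$ is bounded, together with a further condition. In \cite{GT,Tr} this ratio is close to one, and in \cite{BU} the coefficients are H\"older continuous. Abedin, Guti\'errez and Tralli \cite{AGT} treat uniformly continuous symplectic matrices, on balls whose size depends on the modulus of continuity. The obstacle has been the lack of an estimate of Aleksandrov type. For kinetic equations such an estimate was recently found by the AI system Astra, using an auxiliary heat flow; see the exposition \cite{LMM}, and also \cite{HZ}. That argument uses uniform ellipticity.

Equations in $\R^d$ with $\Lambda/\lambda\in L^p$ were studied by Armstrong and Smart \cite{AS}. Bowman \cite{Bo} proved Harnack's inequality for $p>\frac{d-1}2\big(d+2+\sqrt{d(d+4)}\big)$, and disproved it for $p<d-1$ when $d\ge3$.

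Our aim is to remove all three hypotheses of \cite{AGT}, including uniform ellipticity, and to find the exact amount of integrability that replaces them. With $\J$ the standard symplectic matrix, we measure degeneracy by
\begin{equation}\label{defD}
\D(A)=\frac{(\tr A)^{Q+1}}{\det A\;\big(\tr(A\J^tA\J)\big)^{3/2}}.
\end{equation}
This is at most $C(n)(\Lambda/\lambda)^{Q-3/2}$. Let $\mathbf D_q$ be the $L^q$ mean of $\D(A)$ over $B_{2r}$. We prove in Theorem \ref{main} that nonnegative solutions in $B_{2r}$ satisfy
$$\sup_{B_r}u\le\exp\big(C\,\mathbf D_q^{\,q/(q-Q)}\big)\inf_{B_r}u\qquad\text{for }Q<q<\infty .$$
For $q=\infty$ the constant is $\exp(C\mathbf D_\infty\log\mathbf D_\infty)$. In particular, the invariant Harnack inequality holds for all bounded measurable uniformly elliptic coefficients. Both bounds come from Theorem \ref{general}, which only requires $\D(A)\in L^{Q,1}$.

For $n\ge2$ these results are sharp (Theorem \ref{sharp}). No bound in terms of $\mathbf D_Q$ exists, the power $q/(q-Q)$ cannot be lowered, and the logarithm is needed when $q=\infty$. We do not determine the optimal $q$ for $n=1$, nor the optimal integrability exponent for $\Lambda/\lambda$ itself.

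As in \cite{AGT}, critical density estimates are obtained from barriers. Ours come from an equation of Monge--Amp\`ere type and are controlled by a quantity that is monotone along a nonlinear flow. Proving an integral inequality by a flow is a familiar device in affine geometry \cite{An}, and the underlying identities are related to those for horizontally convex functions in \cite{GM,GaT}. The axiomatic scheme of \cite{FGL} is not available here, because the double ball property has no uniform constant. We enlarge contact sets directly instead, as Mooney \cite{Mo} does in $\R^d$. In place of his convexity argument we recognize new contact points by the size of the gradient, an idea akin to the use of cusps by Imbert and Silvestre \cite{IS}.

Section \ref{sec:prel} fixes the notation. The barriers are built in Section \ref{sec:lemmas} and used in Section \ref{sec:density} to prove the density estimates. Harnack's inequality is derived in Section \ref{sec:harnack}, and the examples are in Section \ref{sec:sharp}.

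\section{Preliminaries}\label{sec:prel}

We write $z=(x,t)\in\R^{2n}\times\R$ and $\J=\left(\begin{smallmatrix}0&-I_n\\ I_n&0\end{smallmatrix}\right)$. The group law, the dilations and the vector fields are
$$(x,t)\circ(x',t')=(x+x',t+t'+2\langle\J x,x'\rangle),\quad \delta_r(x,t)=(rx,r^2t),\quad X_i=\partial_{x_i}+2(\J x)_i\partial_t .$$
Thus $[X_i,X_j]=\omega_{ij}T$, where $T=4\partial_t$ and $\omega=\J^t$. We put $X_{i,j}=\frac12(X_iX_j+X_jX_i)$, $\gH u=(X_iu)$ and $\DH u=(X_{i,j}u)$. The last two give the first and second derivatives of $u$ along the horizontal lines $s\mapsto z\circ(se,0)$.

Balls refer to the metric $d(z,z')=\rho(z^{-1}\circ z')$, where $\rho=(|x|^4+t^2)^{1/4}$, and $B_r=B_r(0)$. We have $|B_r(z)|=r^Q|B_1|$. A function on $\Hn$ with $|\gH v|\le1$ is $C$-Lipschitz for $d$. Unless stated otherwise, the constants $c,C>0$ depend only on $n$. Solutions, subsolutions and supersolutions are $C^2$ functions satisfying the equation or inequality almost everywhere.

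A function is \emph{periodic} if it is invariant under left translations by the subgroup $\mathbb Z^{2n+1}$. It is then a function on the compact quotient $\M$, which has volume one. For smooth periodic $v$ we have $\int_\M X_iv=\int_\M Tv=0$.

Let $H$ be a real positive definite $2n\times2n$ matrix. The eigenvalues of $iH^{-1/2}\omega H^{-1/2}$ have the form $\pm1/\sigma_j$ with $\sigma_1,\dots,\sigma_n>0$, and
\begin{equation}\label{sympl}
\det(H+ig\omega)=\prod_{j=1}^n(\sigma_j^2-g^2),\qquad g\in\R .
\end{equation}
The Hermitian matrix $H+ig\omega$ is positive definite exactly when $|g|<\sigma(H):=\min_j\sigma_j$.

\begin{Definition}
For a symmetric matrix $H$, let $G(H)=\sigma(H)^3\det H$ if $H>0$, and $G(H)=0$ otherwise. For $A\ge0$, let $\mu(A)=(\tr(A\J^tA\J))^{1/2}$.
\end{Definition}

Both functions are continuous and nondecreasing in the matrix order, and $G$ is homogeneous of degree $Q+1$. The quantity $\D$ in \eqref{defD} is homogeneous of degree zero. Since $\lambda\Lambda\le\mu(A)^2\le(\tr A)^2$,
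\begin{equation}\label{DK}
(2n)^{2n}\le\D(A)\le C(\Lambda/\lambda)^{Q-3/2}.
\end{equation}
We abbreviate the function $\D(A(z))$ by $\D$.

\begin{Lemma}\label{algebra}
{\rm(i)} If $A,H>0$, then $G(H)\le\D(A)\big(\tr(AH)/\tr A\big)^{Q+1}$.

{\rm(ii)} If $A$ is a convex combination of positive definite matrices $A_i$ of trace one, then $\D(A)\le C\max_i\D(A_i)$.
\end{Lemma}
\begin{proof}
(i) The Hermitian matrix $N=iA^{1/2}\omega A^{1/2}$ satisfies $A^{1/2}HA^{1/2}\ge\pm\sigma(H)N$. Taking the trace in an eigenbasis of $N$ gives $\tr(AH)\ge\sigma(H)(\tr N^2)^{1/2}=\sigma(H)\mu(A)$. Multiply the cube of this inequality by $(\tr(AH))^{2n}\ge\det A\det H$.

(ii) By Carath\'eodory's theorem $A\ge cA_i$ for some $i$, and $\det$ and $\mu$ are monotone.
\end{proof}

\section{Main Lemmas}\label{sec:lemmas}

The goal of this section is Lemma \ref{barrier}. In order to use classical parabolic theory we add a small vertical field. Fix $\epsilon>0$, put $X_0=\sqrt\epsilon\,T$ and $m=2n+1$, and extend $\omega$ by a zero row and column. Then $[X_a,X_b]=\omega_{ab}T$ for $0\le a,b\le2n$. Repeated indices $a,b$ are summed over this range.

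For a smooth periodic $v$, let
$$\bH=\bH[v]=I_m+(X_{a,b}v),\qquad\tau=Tv .$$
The horizontal block of $\bH$ is $H=I+\DH v$. For $g\in\R$ let $R(z,g)=\det(\bH+ig\omega)$, and let $C^{ab}(z,g)$ be the cofactor of the entry $(a,b)$ of $\bH+ig\omega$. The matrix $(C^{ab})$ is Hermitian, and it is positive definite when $\bH+ig\omega$ is. The function
$$E(z,g)=R\,T\tau-C^{ab}X_a\tau X_b\tau$$
is real and even in $g$.

\begin{Lemma}\label{identities}
We have
\begin{gather}
X_aX_b\re C^{ab}=-\frac1{4g^2}\,\partial_g(g^2\partial_gE)\qquad(g\neq0),\label{id1}\\
\partial_gE=-2X_a(\im C^{ab}X_b\tau),\label{id2}\\
\int_\M E(z,0)\,dz=0.\label{id3}
\end{gather}
\end{Lemma}
\begin{proof}
We use functions with values in the exterior algebra on $2m$ generators $\xi^a,\eta^a$. Let $[F]$ be the coefficient of $\xi^0\eta^0\cdots\xi^{2n}\eta^{2n}$ in $F$. Put
$$\alpha=\tfrac12\omega_{ab}\xi^a\xi^b,\qquad\beta=\tfrac12\omega_{ab}\eta^a\eta^b,\qquad\Theta=\omega_{ab}\xi^a\eta^b,$$
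$$\dd=\xi^aX_a,\qquad\dd'=\eta^aX_a,\qquad D=\xi^a\eta^bX_{a,b}=\tfrac12(\dd\dd'-\dd'\dd).$$
The operators $\dd,\dd'$ are odd derivations. The commutation relations give $\dd^2=\alpha T$, $\dd'^2=\beta T$ and $\dd\dd'+\dd'\dd=\Theta T$. Hence
$$D=\dd\dd'-\tfrac12\Theta T=-\dd'\dd+\tfrac12\Theta T,\qquad D^2=(\tfrac14\Theta^2-\alpha\beta)T^2 .$$
For $\kappa\in\C$ let $B=(\bH_{ab}+\kappa\omega_{ab})\xi^a\eta^b$. It differs from $Dv$ by a constant, so
\begin{equation}\label{dB}
\dd B=\alpha\,\dd'\tau-\tfrac12\Theta\,\dd\tau,\qquad\dd'B=-\beta\,\dd\tau+\tfrac12\Theta\,\dd'\tau,\qquad DB=(\tfrac14\Theta^2-\alpha\beta)T\tau .
\end{equation}
Set $Y=(T\tau-\dd\tau\,\dd'\tau)e^B$, and note that $\partial_\kappa Y=\Theta Y$. For $\kappa=ig$ we have $[e^B]=R$, $[\xi^a\eta^be^B]=C^{ab}$ and $[Y]=E$. From \eqref{dB} we obtain
\begin{align*}
De^B=(DB+\dd B\,\dd'B)e^B&=(\tfrac14\Theta^2-\alpha\beta)Y,\\
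\dd(\dd'\tau\,e^B)+\dd'(\dd\tau\,e^B)&=\Theta Y,\\
T(\tau e^B)-\dd(\tau\,\dd'\tau\,e^B)&=Y-\tfrac12\tau\Theta Y .
\end{align*}
The second line says that $\partial_\kappa[Y]=X_a((C^{ab}-C^{ba})X_b\tau)$, which is \eqref{id2}. The third gives \eqref{id3}, since $\partial_\kappa[Y]=0$ at $\kappa=0$.

For \eqref{id1}, let $N$ be the even derivation with $N\eta^a=\xi^a$ and $N\xi^a=0$. It lowers the degree in $\eta$, so $[NF]=0$ for every $F$. We have $N\beta=\Theta$ and $N\Theta=2\alpha$. Since $\bH$ is symmetric and $(\dd\tau)^2=0$, we also have $NY=2\kappa\alpha Y$. Therefore $0=[N(\beta Y)]=[\Theta Y]+2\kappa[\alpha\beta Y]$, and the first line becomes
$$X_{a,b}C^{ab}=\tfrac14\partial_\kappa^2[Y]+\tfrac1{2\kappa}\partial_\kappa[Y].$$
Setting $\kappa=ig$ gives \eqref{id1}.
\end{proof}

We shall run two flows, and the next lemma covers both. Let $\mathcal S_+$ be the cone of real positive definite $m\times m$ matrices.

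\begin{Lemma}\label{flow}
Let $\Phi$ be smooth and concave on $\mathcal S_+$, with positive definite derivative $(\Phi^{ab})$. Suppose that $\Phi^{ab}(\bH)\bH_{ab}\le C(1+|\Phi(\bH)|)$, and that all the sets $\{\|\bH\|\le K,\ \Phi\ge-K\}$ are compact in $\mathcal S_+$. Let $k\in\{0,1\}$ and $f,v_0\in C^\infty(\M)$, with $\bH[v_0]>0$. Then
$$v_s=\Phi(\bH[v])-kv-f,\qquad v|_{s=0}=v_0,$$
has a smooth solution with $\bH[v]>0$ for all $s\ge0$.
\end{Lemma}
\begin{proof}
The fields $X_a$ form a frame on $\M$, so the equation is parabolic and is solvable for a short time. Suppose that the solution exists on $[0,S)$ with $S<\infty$. In this proof constants may depend on $S$ and on all the data. Put $\mathcal P=\partial_s-\Phi^{ab}X_{a,b}+k$. If a vector field $Y$ commutes with every $X_a$, differentiation and concavity give
\begin{equation}\label{lin}
\mathcal Pv_s=0,\qquad\mathcal PYv=-Yf,\qquad\mathcal PY^2v\le-Y^2f .
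\end{equation}
By the maximum principle $v_s$ is bounded, and hence so are $v$ and $\Phi(\bH[v])$. Taking $Y=T$ we also get $T^2v\le C$.

Next we work on $\Hn$ with the right-invariant fields $Y_i=X_i-(\J x)_iT$. We have $|Y_i^2f|+|Y_i^2v_0|\le C(1+|x|^2)$. The function $U=v+|x|^2/2$ satisfies
$$(\partial_s-\Phi^{ab}X_{a,b})U\ge v_s-\Phi^{ab}\bH_{ab}\ge-C .$$
So for $C_1,C_2$ large, $Z=Y_i^2v-C_2e^s(U+C_1)$ satisfies $\mathcal PZ\le0$, and $Z\le0$ at $s=0$. On each interval $[0,S']$ with $S'<S$, the coefficients $\Phi^{ab}$ are bounded, and $Z$ is periodic in $t$ and $O(1+|x|^2)$. Comparison with small multiples of the supersolution $e^{Ks}(1+|x|^4)$, $K=K(S')$, gives $Z\le0$.

On a bounded fundamental domain, the positive quadratic form $\bH$ is thus bounded on the frame $T,Y_1,\dots,Y_{2n}$. Hence $\bH[v]$ stays in a compact subset of $\mathcal S_+$. The equation is then concave and uniformly parabolic along the solution, with $v_s$ and $D^2v$ bounded. The Evans--Krylov $C^{2,\alpha}$ estimate and the Schauder estimates \cite[Chapters XIV and IV]{Li} bound all derivatives up to time $S$. So the solution continues past $S$.
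\end{proof}

Since $\sigma$ is not smooth, we need two substitutes for it. Let $\bH\in\mathcal S_+$ have horizontal block $H$, and let $H'\le H$ be the Schur complement of the entry $\bH_{00}$. Then $\bH+ig\omega>0$ exactly when $|g|<\sigma(H')$, and
\begin{equation}\label{schur}
\det(\bH+ig\omega)=\bH_{00}\prod_j(\sigma_j(H')^2-g^2).
\end{equation}
For $\delta>0$, let $\gamma_\delta(\bH)$ be the unique root in $(0,\sigma(H'))$ of $\det(\bH+ig\omega)=\delta g^m$. It is homogeneous of degree one and satisfies
$$\gamma_\delta(\bH)\le\min\{\sigma(H),(\det\bH/\delta)^{1/m}\}.$$
By the implicit function theorem it is smooth, and its derivative is a positive multiple of $(\re C^{ab})$. It is concave, because the set
$$\{(\bH,g):\ g\ge0,\ \bH+ig\omega>0,\ \det(\bH+ig\omega)^{1/m}\ge\delta^{1/m}g\}$$
is convex. In the same way, the root $h(H)\in(0,\sigma(H))$ of $\det(H+ig\omega)=g^{2n}$ is smooth, increasing, concave and homogeneous of degree one. By \eqref{sympl}, $\sigma/\sqrt2\le h\le\sigma$.

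\begin{Lemma}\label{mass}
If $v_0\in C^\infty(\M)$ and $\bH[v_0]>0$, then
$$\int_\M\det\bH[v_0]\;\sigma(I+\DH v_0)^3\,dz\ge c,$$
where $c$ is independent of $\epsilon$.
\end{Lemma}
\begin{proof}
Apply Lemma \ref{flow} with $\Phi=-1/\gamma_\delta$, $k=0$ and $f=0$. Write $\gamma=\gamma_\delta(\bH[v])$, so that $v_s=-1/\gamma$. By \eqref{lin}, the maxima of $\gamma$, $|\tau|$ and $T\tau$ do not increase in time. They are therefore bounded by a constant $K$ depending on $v_0$ and $\epsilon$, but not on $\delta$ or $s$. We allow $K$ to increase below. Consider
$$\mathcal G(s)=\int_\M\int_0^\gamma(R(z,g)-\delta g^m)g^2\,dg\,dz .$$
Since $\mathcal G(0)$ is at most the integral in the statement, it suffices to bound $\mathcal G(0)$ from below for some $\delta$.

\emph{Step 1: $\mathcal G'\le K\delta$.} The integrand vanishes at $g=\gamma$. Integrating by parts twice in $z$, we get
\begin{align*}
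\mathcal G'&=\int_\M X_aX_b(-1/\gamma)\int_0^\gamma\re C^{ab}g^2\,dg\,dz\\
&=-\int_\M\re C^{ab}(z,\gamma)X_a\gamma X_b\gamma\,dz+\int_\M\int_0^\gamma\Big(\frac1g-\frac1\gamma\Big)g^2X_aX_b\re C^{ab}\,dg\,dz .
\end{align*}
By \eqref{id1}, an integration by parts in $g$, and \eqref{id3}, the last term equals $-\frac14\mathcal E$, where $\mathcal E=\int_\M E(z,\gamma(z))\,dz$. From now on $C^{ab}$ is evaluated at $g=\gamma$. There are two expressions for $\mathcal E$:
$$\mathcal E=\int_\M\big(\delta\gamma^mT\tau-\re C^{ab}X_a\tau X_b\tau\big)\,dz,\qquad\mathcal E=2\int_\M\im C^{ab}X_a\gamma X_b\tau\,dz .$$
The first is the definition. The second follows by integrating \eqref{id2} over $\{0<g<\gamma(z)\}$ and using \eqref{id3}. Write $-\frac14\mathcal E=\frac14\mathcal E-\frac12\mathcal E$ and insert the two expressions in this order. With $w_a=X_a\gamma+\frac i2X_a\tau$, the result is
$$\mathcal G'=-\int_\M C^{ab}w_a\overline{w_b}\,dz+\frac\delta4\int_\M\gamma^mT\tau\,dz\le K\delta .$$

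\emph{Step 2: the time average of $\mathcal G$.} For $0\le g\le\gamma$, \eqref{schur} gives
$$R(z,g)-\delta g^m\ge R(z,g)-R(z,\gamma)\ge\bH_{00}(\gamma^2-g^2)^n .$$
Hence $\mathcal G\ge c\int_\M\gamma^{Q+1}\bH_{00}\,dz$. Here $\bH_{00}=1+\epsilon T\tau$ is a probability density on $\M$, and
$$\int_\M\frac{\bH_{00}}\gamma\,dz=-\frac d{ds}\int_\M\Big(v-\frac\epsilon2\tau^2\Big)dz .$$
For small $\delta$ we have $\gamma_\delta(I_m)\ge\frac12$, so $v\ge\min v_0-2s$ by comparison. Therefore
$$\int_0^S\!\!\int_\M\gamma^{-1}\bH_{00}\,dz\,ds\le2S+K\le3S$$
for some $S$ independent of $\delta$. Jensen's inequality gives $S^{-1}\int_0^S\mathcal G\,ds\ge3^{-Q-1}c$. By Step 1, $\mathcal G(0)\ge3^{-Q-1}c-KS\delta$, and it remains to take $\delta$ small.
\end{proof}

We can now construct the barriers.

\begin{Lemma}\label{barrier}
For every positive $F\in C^\infty(\M)$ there is $v\in C^\infty(\M)$ with
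$$|v|+|\gH v|\le C,\qquad G(I+\DH v)\ge\frac{cF}{\int_\M F}.$$
\end{Lemma}
\begin{proof}
Choose $\epsilon>0$ with $\epsilon\sup|T^2\log F|\le1$. Apply Lemma \ref{flow} with
$$\Phi=\log\det\bH+3\log h(H),\qquad k=1,\qquad f=\log F,\qquad v_0=0 .$$
By \eqref{lin}, $\epsilon T^2v\le1$ at all times, and $v_s\to0$ uniformly as $s\to\infty$. Fix a time at which $|v_s|\le1$. Then
$$Fe^{v-1}\le h(H)^3\det\bH\le Fe^{v+1},\qquad\det\bH\le\bH_{00}\det H\le2\det H .$$
Since $\DH v\ge-I$, Taylor's formula along horizontal lines gives $|\gH v|^2\le2\osc v$. Periodicity gives $\osc v\le C\sup|\gH v|$. Thus $\osc v+|\gH v|\le C$.

Lemma \ref{mass} now yields $c\le e^{\max v}\int_\M F\le Ce^{\min v}\int_\M F$. Consequently $G(H)\ge\frac12Fe^{v-1}\ge cF/\int_\M F$. Finally we subtract a constant from $v$.
\end{proof}

\section{Critical density}\label{sec:density}

Densities will be measured with respect to $\D\,dz$. In this form all constants depend only on $n$. The first lemma uses the barriers to keep contact points away from a set of small weighted measure.

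\begin{Lemma}\label{contact}
For each $M>0$ there is $\epsilon_0=\epsilon_0(n,M)>0$ with the following property. Let $\Lop_Au\le0$ near a compact set $E$ with $\int_E\D<\epsilon_0$. Then there is $v\in C^\infty(\Hn)$ with $|v|,|\gH v|\le\frac14$ such that
$$\DH u\ge\DH v-MI$$
holds at no point of $E$.
\end{Lemma}
\begin{proof}
The function $F_0=G(\DH u+(M+1)I)$ is continuous. By Lemma \ref{algebra}(i), $F_0\le(M+1)^{Q+1}\D$ almost everywhere. Take a smooth compactly supported majorant of $F_0\mathbf 1_E$ with nearly the same integral, sum its lattice translates, and add a small constant. This gives a positive $F\in C^\infty(\M)$ with $F\ge F_0$ on $E$ and $\int_\M F\le(M+1)^{Q+1}\epsilon_0$.

Let $v$ be the function of Lemma \ref{barrier}, multiplied by a small dimensional constant. Since $G$ is monotone and homogeneous, $G(I+\DH v)\ge cF/\int_\M F>F$ when $\epsilon_0$ is small. At a point of $E$ where the displayed inequality held, we would have $F_0\ge G(I+\DH v)>F$, a contradiction.
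\end{proof}

\begin{Lemma}\label{sub}
Let $\Lop_Au\ge0$ near $\overline{B_r(z_0)}$. If $u(z_0)=M>0$ and $u\le2M$ in $B_r(z_0)$, then
$$\int_{B_r(z_0)\cap\{u\ge M/2\}}\D\ge cr^Q .$$
\end{Lemma}
\begin{proof}
We may assume that $z_0=0$ and $r=M=1$. If the integral is small, apply Lemma \ref{contact} to $-u$ on $E=\overline{B_1}\cap\{u\ge\frac12\}$. The function $-u+2\rho^4-v$ is at most $-\frac34$ at $0$ and at least $-\frac14$ on $\partial B_1$. It therefore attains its minimum over $\overline{B_1}$ at an interior point, which lies in $E$. There $\DH(-u)\ge\DH v-CI$, a contradiction.
\end{proof}

In the rest of this section we assume that
\begin{equation}\label{normal}
u\ge0\ \text{ and }\ \Lop_Au\le0\ \text{ in }B_{20},\qquad u(z_*)\le1\ \text{ for some }z_*\in B_1 .
\end{equation}
For a constant $L=L(n)\ge2$ fixed below and $k=0,1,\dots$, consider the sets where a cone touches $u$ from below:
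$$\Gamma_k=\{z\in\overline{B_{19}}:\ u(z')\ge u(z)-L^kd(z,z')\text{ for all }z'\in\overline{B_{19}}\}.$$
They are compact and increasing. We have $u\le21L^k$ on $\Gamma_k$, and $|\gH u|\le L^k$ on $\Gamma_k\cap B_{19}$. A minimum point of $u+d(\cdot,z_*)$ over $\overline{B_{19}}$ belongs to $\Gamma_0\cap B_2$.

The essential feature of the next lemma is that it produces points \emph{outside} $\Gamma_k$.

\begin{Lemma}\label{new}
If $z_1\in B_3\setminus\Gamma_k$ and $r=\dist(z_1,\Gamma_k)$, then
$$\int_{B_{3r}(z_1)\cap(\Gamma_{k+1}\setminus\Gamma_k)}\D\ge cr^Q .$$
\end{Lemma}
\begin{proof}
Since $r<5$, we have $\overline{B_{3r}(z_1)}\subset B_{19}$. Replacing $u$ by $u(z_1\circ\delta_rz)/(L^kr)$, we may take $z_1=0$, $r=1$ and $k=0$. The ball $\overline{B_{19}}$ becomes a compact set $\mathcal B$ containing $\overline{B_3}$ in its interior. The set $\Gamma_0$ misses $B_1$ and contains a point $z_0$ with $\rho(z_0)=1$.

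Fix a smooth $\vartheta$, constant near $0$, with $0\le\vartheta'\le1$ and $\vartheta(s)=s$ for $s\ge\frac12$. The function $N=\vartheta(\rho)-\frac12|x|$ is $\frac32$-Lipschitz, and $N\ge\rho/2$. Recall that $\gH\rho=\rho^{-3}(|x|^2x+t\J x)$. So if $z\neq0$ and $x=|x|e$ with $|e|=1$,
\begin{equation}\label{grad}
\Big|\gH\rho-\frac e2\Big|^2=\Big(\frac{|x|^3}{\rho^3}-\frac12\Big)^2+\frac{t^2|x|^2}{\rho^6}\ge c_1^2>0,
\end{equation}
because the two terms have no common zero on $\{\rho=1\}$. Let $M=\max\{10,3/c_1\}$. Choose $L$ so that $MN-v$ is $L$-Lipschitz whenever $|\gH v|\le\frac14$.

The compact set
$$E=\Gamma_1\cap\overline{B_3}\cap\big(\overline{B_{1/2}}\cup\{|\gH u|\ge2\}\big)$$
is disjoint from $\Gamma_0$. Suppose that $\int_E\D$ is small, and take $v$ from Lemma \ref{contact}, applied with the constant $M\sup\|\DH(\vartheta(\rho))\|$. Let $\bar z=(\bar x,\bar t)$ minimize $u+MN-v$ over $\mathcal B$. Then $\bar z\in\Gamma_1$ by the choice of $L$. Comparing with $z_0\in\Gamma_0$ gives
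$$\tfrac M2\rho(\bar z)\le u(z_0)-u(\bar z)+M+\tfrac12\le\rho(\bar z)+M+\tfrac32,$$
so $\rho(\bar z)<3$.

Write $\bar x=|\bar x|e$ with $|e|=1$. The smooth function $N_e=\vartheta(\rho)-\frac12\langle x,e\rangle$ lies above $N$ and agrees with it at $\bar z$. Hence $\bar z$ also minimizes $u+MN_e-v$. If $\rho(\bar z)>\frac12$, then \eqref{grad} gives $|\gH u(\bar z)|\ge Mc_1-\frac14\ge2$. Thus $\bar z\in E$ in all cases. But $\DH u\ge\DH v-M\DH(\vartheta(\rho))$ at $\bar z$, contrary to the choice of $v$.
\end{proof}

For $j=0,1,\dots$ define
\begin{equation}\label{Dj}
D_j=\sup\Big\{\frac1{|E|}\int_E\D:\ E\subset B_{20},\ |E|=2^{-j}|B_{20}|\Big\}.
\end{equation}
If $\D$ is integrable these numbers are finite, and $1\le D_j\le D_{j+1}\le2D_j$.

\begin{Theorem}\label{weak}
Assume \eqref{normal} and $\D\in L^1(B_{20})$. There is $C_0=C_0(n)$ such that, with $T_j=\exp\big(C_0(D_0+\dots+D_j)\big)$,
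$$|\{u>T_j\}\cap B_2|\le2^{-j}|B_{20}|\qquad\text{for all }j\ge0 .$$
\end{Theorem}
\begin{proof}
Suppose that $\varrho\le3$ and that $\dist(\cdot,\Gamma_k)\le r\le5$ on $B_\varrho$. For $l\ge k$, apply Vitali's covering lemma to the balls of radius $3\dist(z,\Gamma_l)$ centered at the points $z\in B_\varrho\setminus\Gamma_l$. Lemma \ref{new} gives
$$|B_\varrho\setminus\Gamma_l|\le C\int_{B_{\varrho+3r}\cap(\Gamma_{l+1}\setminus\Gamma_l)}\D .$$
The domains of integration are disjoint for different $l$. Summing over $k\le l<k'$, we find
\begin{equation}\label{summed}
(k'-k)\,|B_\varrho\setminus\Gamma_{k'}|\le C\int_{B_{\varrho+3r}\setminus\Gamma_k}\D .
\end{equation}

Put $r_j=21\cdot2^{-j/Q}$ and fix $j_0=j_0(n)$ with $3\sum_{j\ge j_0}r_j\le1$. Let $\varrho_{j_0}=3$ and $\varrho_{j+1}=\varrho_j-3r_j$, so that $\varrho_j\ge2$. We construct integers $k_j$, $j\ge j_0$, such that
\begin{equation}\label{induct}
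|B_{\varrho_j}\setminus\Gamma_{k_j}|\le2^{-j}|B_{20}|.
\end{equation}
By \eqref{summed} with $k=0$ and $r=5$, we can take $k_{j_0}\le CD_0$. If \eqref{induct} holds for $j$, then every ball of radius $r_j$ inside $B_{\varrho_j}$ meets $\Gamma_{k_j}$. So \eqref{summed} applies with $\varrho=\varrho_{j+1}$, $r=r_j$ and $k=k_j$, and its right-hand side is at most $C2^{-j}D_j$. Thus we can take $k_{j+1}\le k_j+CD_j$.

Since $u\le21L^{k_j}$ on $\Gamma_{k_j}$, the theorem follows for $j\ge j_0$. For $j<j_0$ we use $k_{j_0}$.
\end{proof}

\section{Conclusions and Harnack's inequality}\label{sec:harnack}

We now combine Theorem \ref{weak} with Lemma \ref{sub} through the classical chain of points along which $u$ doubles (compare \cite{KS}). To reach the critical exponent, we use the fact that the steps of the chain involve essentially disjoint level sets.

\begin{Theorem}\label{general}
There are $c_0,C_0>0$, depending only on $n$, with the following property. Let $u\ge0$ solve $\Lop_Au=0$ in $B_{20r}(z)$, and define $D_j$ by \eqref{Dj} with $B_{20r}(z)$ in place of $B_{20}$. If $J\ge0$ satisfies
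\begin{equation}\label{tail}
\sum_{j\ge J}2^{-j/Q}D_j\le c_0,
\end{equation}
then
$$\sup_{B_r(z)}u\le2\exp\Big(C_0\sum_{j=0}^JD_j\Big)\inf_{B_r(z)}u .$$
\end{Theorem}

The sum $\sum_{j\ge0}2^{-j/Q}D_j$ is comparable to the normalized norm of $\D$ in the Lorentz space $L^{Q,1}$. Such a $J$ therefore exists whenever $\D\in L^{Q,1}(B_{20r}(z))$.

\begin{proof}
We may take $z=0$ and $r=1$. It is enough to show that \eqref{normal} implies $u\le2T_J$ in $B_1$. Suppose instead that $u(z_0)>2T_J$ for some $z_0\in B_1$. For $i\ge0$ put
$$M_i=2^iu(z_0),\qquad E_i=B_2\cap\{M_i/2\le u\le2M_i\},\qquad m_i=\int_{E_i}\D .$$
The indices $i$ split into the blocks $I_j=\{i:2T_j<M_i\le2T_{j+1}\}$, $j\ge J$, and $\#I_j\le CD_j$. For $i\in I_j$ we have $E_i\subset\{u>T_j\}$, and each point lies in at most three of the sets $E_i$. By Theorem \ref{weak}, $\sum_{i\in I_j}m_i\le C2^{-j}D_j$. H\"older's inequality on each block gives
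$$\sum_im_i^{1/Q}\le C\sum_{j\ge J}D_j^{1-1/Q}(2^{-j}D_j)^{1/Q}\le Cc_0 .$$

Given $z_i\in B_{3/2}$ with $u(z_i)=M_i$, let $r_i$ be the largest radius in $(0,\frac12]$ such that $u\le2M_i$ in $B_{r_i}(z_i)$. Lemma \ref{sub} gives $r_i\le C_1m_i^{1/Q}$. Choose $c_0$ so that $C_1\sum_im_i^{1/Q}<\frac12$. Then $r_i<\frac12$, so there is $z_{i+1}\in\overline{B_{r_i}(z_i)}$ with $u(z_{i+1})=M_{i+1}$. Starting from $z_0$, this produces an infinite sequence which stays in $B_{3/2}$ and along which $u\to\infty$. This contradicts the continuity of $u$.
\end{proof}

\begin{Theorem}\label{main}
Let $n\ge1$ and $Q<q\le\infty$. Let $A$ be measurable, symmetric and almost everywhere positive definite in $B_{2r}(z)$, with
$$\mathbf D_q:=|B_{2r}|^{-1/q}\|\D(A)\|_{L^q(B_{2r}(z))}<\infty .$$
Then every nonnegative $u\in C^2(B_{2r}(z))$ with $\Lop_Au=0$ almost everywhere satisfies
$$\sup_{B_r(z)}u\le\mathbf C\inf_{B_r(z)}u,\qquad
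\mathbf C=\begin{cases}\exp\big(C(n,q)\,\mathbf D_q^{\,q/(q-Q)}\big),&q<\infty,\\[2pt] \exp\big(C(n)\,\mathbf D_\infty\log\mathbf D_\infty\big),&q=\infty.\end{cases}$$
\end{Theorem}
\begin{proof}
Here constants may depend on $q$. Any two points of $B_r(z)$ are joined by a chain of boundedly many overlapping balls of radius $r/20$ centered in $B_r(z)$. We apply Theorem \ref{general} to each of these balls. By H\"older's inequality $D_j\le C2^{j/q}\mathbf D_q$, so \eqref{tail} holds for some $J$ with $2^{J(1/Q-1/q)}\le C\mathbf D_q$. If $q<\infty$, then
$$\sum_{j\le J}D_j\le C2^{J/q}\mathbf D_q\le C\mathbf D_q^{\,q/(q-Q)}.$$
If $q=\infty$, the sum is at most $(J+1)\mathbf D_\infty\le C\mathbf D_\infty\log\mathbf D_\infty$.
\end{proof}

We record three consequences.

First, by \eqref{DK}, Harnack's inequality holds whenever $\Lambda/\lambda\in L^p$ with $p>Q(Q-\frac32)$. In $\mathbb H^1$ this means $p>10$.

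Second, if $\Lambda/\lambda\le K$, the inequality holds on all balls with the constant
$$\exp\big(CK^{Q-3/2}\log(2K)\big).$$
This contains Theorems 5.1 and 5.2 of \cite{AGT}. The usual iteration then gives interior H\"older estimates depending only on $n$ and $K$.

Third, suppose that $\liminf_{R\to\infty}|B_R|^{-1}\int_{B_R}\D^q<\infty$ for some $q>Q$. Then every solution in $\Hn$ that is bounded below is constant, as one sees by applying the theorem to $u-\inf u$.

\section{Sharpness}\label{sec:sharp}

\begin{Theorem}\label{sharp}
Let $n\ge2$ and $Q\le q\le\infty$. There is a sequence of smooth positive definite matrices $A$ and smooth positive solutions $u$ of $\Lop_Au=0$ in $B_2$, along which $\mathbf h:=\log(\sup_{B_1}u/\inf_{B_1}u)\to\infty$ and
\begin{itemize}
\item[(a)] $\mathbf D_Q$ stays bounded, if $q=Q$;
\item[(b)] $\mathbf h\ge\mathbf D_q^{\,q/(q-Q)-o(1)}$, if $Q<q<\infty$;
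\item[(c)] $\mathbf h\ge c\,\mathbf D_\infty\log\mathbf D_\infty$, if $q=\infty$.
\end{itemize}
\end{Theorem}

Thus, for $n\ge2$, Harnack's inequality holds with a constant depending only on $n$, $q$ and a bound for $\mathbf D_q$ if and only if $q>Q$.

We first write down a function and then find the coefficients by the following lemma.

\begin{Lemma}\label{glue}
Let $W$ be smooth and $K$ continuous on an open set $O$. Suppose that for every $z\in O$ there are $A^\pm>0$ with $\D(A^\pm)\le K(z)$ and $\pm\tr(A^\pm\DH W(z))>0$. Then $\Lop_AW=0$ in $O$ for a smooth $A>0$ with $\tr A=1$ and $\D(A)\le CK$.
\end{Lemma}
\begin{proof}
Normalize $A^\pm$ to have trace one. The strict inequalities persist near $z$, so a convex combination of $A^\pm$ with smooth weights annihilates $\DH W$ there. Glue these local choices by a partition of unity and use Lemma \ref{algebra}(ii).
\end{proof}

We identify $\R^{2n}$ with $\C^n$ through $w_j=x_j+ix_{n+j}$, so that $\J$ is multiplication by $i$. If $\Pi$ is the orthogonal projection onto a real or a complex hyperplane, then
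\begin{equation}\label{muPi}
\mu(\Pi)^2=2n-2>0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{sharp}(c)]
For $N$ large let $u=e^f$, where $f=3Nx_1-N\log(1+N|w_2|^2)$. Then $\DH u/u=D^2f+Df\otimes Df$. Put $\beta=2N^2/(1+N|w_2|^2)$. The matrix $D^2f$ acts only in the $w_2$-plane. It has the eigenvalue $-\beta$ in the angular direction $e$, which is orthogonal to $Df$. (At $w_2=0$, let $e$ be any unit vector of that plane.) Its other eigenvalue in that plane lies in $[-\beta,\beta]$.

In $B_2$ we have $9N^2\le|Df|^2\le CN\beta$. Hence $\tr\DH u\ge5N^2u$, and we take $A^+=I$. Let $\Pi$ project onto $(Df)^\perp$, and put $A^-=\Pi+e\otimes e+(c/N)I$. For small $c$,
$$\tr(A^-\DH u)/u\le-\beta+Cc\beta<0,$$
and $\D(A^-)\le CN$ by \eqref{muPi}. By Lemma \ref{glue}, $u$ solves an equation with $\mathbf D_\infty\le CN$. Finally, $\mathbf h\ge N\log(1+N/4)$.
\end{proof}

For (a) and (b) we construct a function $W$ that is huge in a thin neighborhood of an almost complex hypersurface, which winds around a curve inside a narrowing horn. The hypersurface bends in every normal direction, and this will give $A^+$. It has real codimension two, and this will give $A^-$.

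Use the coordinates
$$a=e^{x_1},\qquad b=ax_{n+1},\qquad\zeta_j=aw_j\ \ (j\ge2),\qquad s=a^2(t-2x_1x_{n+1})+2a .$$
For large $a$, put $k=\sqrt a$ and $\ell=\log k$, and define
$$h=\zeta_2-e^{ia-b},\qquad y=|h|,\qquad\varphi=\Big(1+\frac{\cosh ky}k\Big)^{1/\ell}-1,$$
$$P=b^2+(s-b)^2+\sum_{j\ge3}|\zeta_j|^2,\qquad\psi=1-P-\varphi,$$
$$W=\big(e^aS(a\psi)\big)^M,\qquad\text{where }S(r)=\log(1+e^r).$$
The functions $\varphi$, $\psi$ and $W$ are smooth because $\cosh$ is even. Let
$$\mathcal T=\{a\ge a_0,\ \psi\ge-4\}.$$
On $\mathcal T$ we have $0\le P,\varphi\le5$, and hence $ky\le C\ell$.

\begin{Lemma}\label{saddle}
If $M$ and then $a_0$ are large enough, then at each point of $\mathcal T$ there are $A^\pm>0$ with $\D(A^\pm)\le Ca$ and $\pm\tr(A^\pm\DH W)>0$.
\end{Lemma}
\begin{proof}
Write $\nabla=a^{-1}\gH$ and $\nabla^2=a^{-2}\DH$. These obey the usual chain rule. Below, $o(1)$ refers to $a\to\infty$, uniformly on $\mathcal T$. Until $M$ is fixed, constants do not depend on it.

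\emph{Step 1: the geometry.} In the new coordinates the fields $Z_i=a^{-1}X_i$ are
$$Z_1=\partial_a-(4b+2)\partial_s+a^{-1}(b\partial_b+\zeta\cdot\partial_\zeta+2s\partial_s),\qquad Z_{n+1}=\partial_b,$$
$$Z_j=\partial_{\re\zeta_j}-2\im\zeta_j\,\partial_s,\qquad Z_{n+j}=\partial_{\im\zeta_j}+2\re\zeta_j\,\partial_s\qquad(2\le j\le n),$$
where $\zeta\cdot\partial_\zeta$ is the real Euler field. Moreover $a^{-2}X_iX_j=Z_iZ_j+a^{-1}\delta_{i1}Z_j$. So $\nabla$ and $\nabla^2$ of $a$, $h$ and $P$ are bounded on $\mathcal T$. For a unit vector $\mathbf e=(e_1,\dots,e_n)\in\C^n$,
$$\nabla a\cdot\mathbf e=\re e_1,\quad\nabla h\cdot\mathbf e=e_2-ie^{ia-b}e_1+o(1),\quad\nabla^2h(\mathbf e,\mathbf e)=e^{ia-b}e_1^2+o(1).$$
Let $\Pi$ be the orthogonal projection onto $\ker\nabla h$. It is within $o(1)$ of the projection onto the complex hyperplane $V=\{e_2=ie^{ia-b}e_1\}$. Write $h=ye^{i\theta}$, with $\theta$ arbitrary if $y=0$, and put $\mathcal S=\re(e^{-i\theta}\nabla^2h)$. Choosing the argument of $e_1$, we find a unit vector $\mathbf e_*\in\ker\nabla h$ with
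\begin{equation}\label{bend}
\mathcal S(\mathbf e_*,\mathbf e_*)\le-c .
\end{equation}

We claim that, for $\nu\ge0$,
\begin{equation}\label{nocrit}
|\Pi(\nabla a-\nu\nabla P)|\ge c(1+\nu)\qquad\text{if }P\ge\tfrac14\text{ or }\nu\le4 .
\end{equation}
Indeed $\zeta_2=e^{ia-b}+o(1)$. So for unit $\mathbf e\in V$, up to $o(1)$,
$$\nabla P\cdot\mathbf e=2(2b-s)\im e_1-2(s-b)p(b)\re e_1+\sum_{j\ge3}\big(2\re(\bar\zeta_je_j)+4(s-b)\im(\bar\zeta_je_j)\big),$$
where $p(b)=4b+2-2e^{-2b}$ has the sign of $b$. Let $\nu_1,\nu_2\ge0$ have sum one, and suppose that the limiting form of $\nu_1\nabla a-\nu_2\nabla P$ vanishes on $V$. Then $\nu_2>0$, $\zeta_j=0$ for $j\ge3$, $s=2b$, and $\nu_1+2\nu_2bp(b)=0$. Thus $\nu_1=0$ and $P=0$. The claim follows by compactness.

\emph{Step 2: the profile.} Regard $\varphi$ as a function of $(y,a)$, and let $\varphi_0=\log(1+\varphi)$. Then
$$\partial_y\varphi_0=\frac k\ell\,\frac{\sinh ky}{k+\cosh ky},\qquad\partial_y^2\varphi_0=\frac{k^2}\ell\,\frac{k\cosh ky+1}{(k+\cosh ky)^2}.$$
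Using $r/(1+r)\le\tanh r\le r$ and $ky\le C\ell$, we see that $\varphi_{yy}$ and $\varphi_y/y$ both lie between
$$\frac{ck^2}{\ell^2}\,\frac{\cosh ky}{k+\cosh ky}\qquad\text{and}\qquad\frac{Ck^2}{\ell}\,\frac{\cosh ky}{k+\cosh ky}.$$
Consequently
\begin{equation}\label{profile}
c\beta\le\varphi_{yy},\ \varphi_y/y\le Ck(1+\varphi_y),\qquad\text{where }\beta:=k/\ell^2+\varphi_y^2 .
\end{equation}
Also $0\le\varphi_y\le Ck/\ell$, and $\varphi_y\ge ck/\ell$ wherever $\varphi\ge\frac12$. Since $\partial_a=(2a)^{-1}k\partial_k$, differentiation gives $\varphi_a=O(1/a)$, $\varphi_{aa}=O(\ell/a^2)$ and $\varphi_{ay}=O(k/a)$. Therefore
$$\Pi\nabla\varphi=o(1),\qquad\nabla^2\varphi=\mathcal N+\varphi_y\mathcal S+o(1).$$
Here $\mathcal N\ge0$ is the pullback by $\nabla h$ of the Hessian of $\varphi$ in the $h$-plane. It satisfies $\Pi\mathcal N=0$, and its two nonzero eigenvalues obey the bounds \eqref{profile}.

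\emph{Step 3: the Hessian of $W$.} The function $S$ is convex, $\log S$ is concave, $S(r)\ge r$, and $0<S'\le\min\{1,S\}$. Evaluating at $a\psi$, put
$$\nu=aS'/S,\qquad\vartheta=1-SS''/S'^2\in[0,1],\qquad\xi=\nabla a+\nu a^{-1}\nabla(a\psi).$$
Since $\psi\le1$, we have $\frac12\le\nu\le a$. If $\psi\ge\frac14$, then $\nu\le4$. By Step 2,
$$\Pi\xi=\Pi(\nabla a-\nu\nabla P)+o(1)\nu,\qquad|\xi|\le C\nu(1+\varphi_y),$$
and
$$\mathbf W:=\frac{\nabla^2W}{MW}=M\,\xi\otimes\xi-\vartheta\,(\xi-\nabla a)\otimes(\xi-\nabla a)-\nu\big(\mathcal N+\varphi_y\mathcal S+O(1)\big).$$

\emph{Step 4: the matrix $A^+$.} Let $A^+=\Pi+C_1\mathbf e_*\otimes\mathbf e_*+(c_1/k)I$. By \eqref{bend} and \eqref{profile}, we can fix $C_1$ and $c_1$ so that $\tr(A^+\mathcal S)\le-1$ and $\tr(A^+\mathcal N)\le\frac12(1+\varphi_y)$. Then
$$\tr(A^+\mathbf W)\ge(M-2)|\Pi\xi|^2+\nu(\tfrac12\varphi_y-C).$$
If $P\ge\frac14$ or $\nu\le4$, this is positive by \eqref{nocrit} once $M$ is large, and we now fix $M$. Otherwise $P<\frac14$ and $\psi<\frac14$, so $\varphi>\frac12$. Then $\varphi_y\ge ck/\ell$, and the expression is positive for large $a$. Finally $\det A^+\ge c/k^2$, so \eqref{muPi} gives $\D(A^+)\le Ca$.

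\emph{Step 5: the matrix $A^-$.} Let $\Pi'$ project onto a real hyperplane orthogonal to $\xi$, and put $A^-=\Pi'+(c_2/a)I$. This hyperplane meets the two-dimensional range of $\mathcal N$ in at least a line, so $\tr(\Pi'\mathcal N)\ge c\beta$. Moreover $1+\varphi_y=o(\beta)$ and $|\xi|^2\le Ca\nu\beta$. Hence
$$\tr(A^-\mathbf W)\le\nu\beta\,(CMc_2-c+o(1))<0$$
for $c_2$ small and $a$ large. By \eqref{muPi}, $\D(A^-)\le Ca$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(a) and (b)]
Apply Lemmas \ref{saddle} and \ref{glue} on $O=\{a>a_0+1,\ \psi>-3\}$, and join the resulting matrix to $I/(2n)$ by a cutoff. We obtain a smooth $A>0$ on $\Hn$, of trace one, such that
$$\Lop_AW=0\ \text{ on }\mathcal T':=\{a\ge a_0+2,\ \psi\ge-2\},\qquad\D(A)\le C+Ca\mathbf 1_{\mathcal T}.$$
Let $\widetilde W=\chi_1(a)\chi_2(\psi)W$, where the cutoff is supported in the interior of $\mathcal T$, takes values in $[0,1]$, and equals one on $O$. Where $-4\le\psi\le-2$ we have $W\le e^{-Ma}$, and two horizontal derivatives cost only a power of $a$. The set $\mathcal T\cap\{a\le a_0+2\}$ is compact. So $\DH\widetilde W$ is bounded outside $\mathcal T'$, and $|\Lop_A\widetilde W|\le C$ on $\Hn$.

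For large $R$, let $z_R$ be the point with $x_1=R$, $P=0$ and $h=0$. There $\psi\ge\frac12$, so $\widetilde W(z_R)\ge\exp(e^R)$. Given $r\ge1$, solve
$$(\Lop_A+\epsilon\partial_t^2)v_\epsilon=-\Lop_A\widetilde W\ \text{ in }B_{2r}(z_R),\qquad v_\epsilon=0\ \text{ on }\partial B_{2r}(z_R).$$
Comparison with multiples of $4r^2-|x-x(z_R)|^2$ gives $|v_\epsilon|\le C_2r^2$. A weak-$*$ limit $v$ as $\epsilon\to0$ solves $\Lop_Av=-\Lop_A\widetilde W$ in the sense of distributions. Up to a first order term, $\Lop_A$ is a sum of squares of smooth bracket generating vector fields. It is therefore hypoelliptic \cite{Ho}, and $v$ is smooth.

Thus $u=\widetilde W+v+2C_2r^2$ is a smooth positive solution in $B_{2r}(z_R)$. Since $B_r(z_R)$ contains points outside $\mathcal T$,
\begin{equation}\label{ratio}
\sup_{B_r(z_R)}u\Big/\inf_{B_r(z_R)}u\ge cr^{-2}\exp(e^R).
\end{equation}

On a slice $\{x_1=\text{const}\}$, Lebesgue measure is $a^{1-Q}\,db\,d\zeta\,ds$. In $\mathcal T$ these variables are bounded, and $\zeta_2$ lies in a disc of area at most $C\ell^2/a$. So the slice of $\mathcal T$ has measure at most $Cx_1^2a^{-Q}$, and
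$$\frac1{|B_{2r}|}\int_{B_{2r}(z_R)}\D(A)^q\le C_q+C_qr^{-Q}\int_0^{R+2r}x_1^2e^{(q-Q)x_1}\,dx_1 .$$
If $q=Q$, take $r=R$. The mean is then at most $C+CR^{3-Q}\le C$, while the ratio in \eqref{ratio} tends to infinity. If $q>Q$, take $r=1$. Then $\mathbf D_q^q\le C_qR^2e^{(q-Q)R}$, while the logarithm of the ratio is at least $e^R/2$. A translation and a dilation carry $B_{2r}(z_R)$ to $B_2$, which proves (a) and (b).
\end{proof}

\end{document}
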